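# Odd-degree unirational parametrizations of all special cubic fourfolds of discriminant not divisible by 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex cubic fourfold in a Hassett divisor $\mathcal C_d$ with $4\nmid d$ has a unirational parametrization of odd degree, at most $d/2+\sqrt{2d}+2$. For $d=2(n^2+n+1)$ with $n\ge3$, the general member has one of degree exactly $n^2-n+1$. The case $n=4$ is a theorem of Lai. The main tool is a parity formula for the chords of arbitrarily singular surfaces in a cubic fourfold.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset\mathbb P^5$ be a smooth cubic fourfold with hyperplane class $h$. For $Z\in H^4(X,\mathbb Z)$ put
$$\deg Z=Z\cdot h^2,\qquad \operatorname{disc}Z=3Z^2-(\deg Z)^2 .$$
The locus $\mathcal C_d$ consists of the cubics having a Hodge class $Z$ of discriminant $d$ such that $\langle h^2,Z\rangle$ is saturated. It is nonempty exactly when $d>6$ and $d\equiv0,2\pmod 6$. It is then an irreducible divisor in the 20-dimensional moduli space [H00].

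A *unirational parametrization* of $X$ is a dominant rational map $\mathbb P^4\dashrightarrow X$. There is always one of degree 2, so one of odd degree implies that $X$ has an integral decomposition of the diagonal. Voisin [V, Theorem 5.6] proved that such a decomposition exists whenever $X\in\mathcal C_d$ with $4\nmid d$. This raised the question whether these cubics have parametrizations of odd degree; see [H16] and the introduction of [L].

### Previous results

- Hassett and Tschinkel [HT, §7] constructed parametrizations from the chords of a rational scroll. For $d=2(n^2+n+1)$ their construction has degree $n^2-n+1$, *provided that* a certain scroll of degree $2n+1$ has isolated singularities. For the scrolls with $n=3$, see [FV].
- Using surfaces found by Nuer [N], Hassett [H16, Corollary 39] obtained odd degrees for the general member of $\mathcal C_d$ when $d=14,18,26,30,38$.
- Lai [L] verified the hypothesis of Hassett and Tschinkel for $n=4$, with the help of a computer. He obtained degree 13 for the general member of $\mathcal C_{42}$.
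- Russo and Staglianò [RS1, RS2] proved rationality for $d=26,38,42$, the case $d=14$ being classical. By [KT], rationality holds for every member of these four divisors.

There are also countably many loci of rational cubics of codimension at least two. To my knowledge, however, the six divisors above were the only ones whose general member was known to have a parametrization of odd degree.

### New results

We answer the question completely.

**Theorem A.** *If $4\nmid d$, then every $X\in\mathcal C_d$ has a unirational parametrization of odd degree at most $d/2+\sqrt{2d}+2$.*

We also prove the hypothesis of Hassett and Tschinkel for all $n\geq 3$.

**Theorem B.** *Let $n\ge3$ and $d=2(n^2+n+1)$. A general $X\in\mathcal C_d$ contains a rational scroll of degree $2n+1$ with finitely many singular points, and has a unirational parametrization of degree exactly $n^2-n+1$. Every $X\in\mathcal C_d$ has one of odd degree at most $n^2-n+1$.*

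For integral surfaces $S,T\subset X$, put $S*T=S\times T$ if $S\ne T$, and $S*S=\operatorname{Sym}^2S$. The *chord map*
$$\rho_{S,T}:S*T\dashrightarrow X$$
sends $(y,z)$ to the third point of $X$ on the line $\overline{yz}$. We set $\deg\rho_{S,T}=0$ if the general such line lies in $X$ or if the map is not dominant. If $S$ and $T$ are rational, so is $S*T$. All our parametrizations are chord maps, and for chord maps the condition on $d$ is optimal.

**Theorem C.** *For a smooth cubic fourfold $X$, the following are equivalent:*

1. *$X\in\mathcal C_d$ for some $d$ with $4\nmid d$;*
2. *$\deg\rho_{S,T}$ is odd for some rational surfaces $S,T\subset X$;*
3. *$\deg\rho_{S,T}$ is odd for some integral surfaces $S,T\subset X$.*

We do not decide whether the remaining cubics have odd-degree parametrizations of another kind.

Theorem A implies Voisin's theorem. It can also be combined with Fay's preprint [Fa, Theorem 1.1], by which the very general member of $\mathcal C_{6p}$ is irrational for every prime $p\equiv5\pmod 6$. This gives infinitely many 19-dimensional families whose very general member is irrational and has parametrizations of coprime degrees. The first varieties with these two properties were found in [YYZ]. Our proofs do not use [Fa].

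The earlier applications of the chord construction required control of the singularities of a surface. We show that the parity of $\deg\rho_{S,T}$ is determined by cohomology classes, whatever the singularities are. General existence theorems for rational curves on the variety of lines then supply the surfaces. Mongardi and Ottem [MO] used such curves in a similar way to reprove the integral Hodge conjecture for $X$.

## 2. The variety of lines

Write $\mathbb P^5=\mathbb P(V)$. Let $G=\operatorname{Gr}(2,V)$, with tautological subbundle $U$. Let $F=F(X)\subset G$ be the variety of lines, and let $g$ be its Plücker class.

By [BD], $F$ is a hyperkähler fourfold of $K3^{[2]}$ type, and the universal line induces an isomorphism
$$\alpha:H^4(X,\mathbb Z)\to H^2(F,\mathbb Z)$$
compatible with Hodge structures. Let $q$ be the Beauville–Bogomolov form. Then $\alpha(h^2)=g$ and $q(g)=6$. Moreover $\alpha$ maps $(h^2)^\perp$ onto $g^\perp$, and $q(\alpha(w))=-w^2$ for $w\in(h^2)^\perp$.

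The transpose of $\alpha$ is an isomorphism $\varphi:H_2(F,\mathbb Z)\to H^4(X,\mathbb Z)$. It sends a curve to the cycle swept out by its lines. Use $q$ to embed $H_2(F,\mathbb Z)$ in $H^2(F,\mathbb Q)$. For $w\perp h^2$ we have $\varphi^{-1}(\frac D3h^2+w)=\frac D6g-\alpha(w)$. Hence
$$\varphi(g/2)=h^2,\qquad \deg\varphi(\beta)=\beta\cdot g,\qquad \operatorname{disc}\varphi(\beta)=\tfrac12(\beta\cdot g)^2-3q(\beta).\tag{1}$$

We use the following theorem of Charles, Mongardi and Pacienza [CMP, Theorem 1.1 and Remarks 1.2, 1.4(iii)]; see also [OSY, Theorem 0.1].

> **(RC)** Let $Y$ be a projective hyperkähler fourfold of $K3^{[2]}$ type with Picard number one. Then the primitive Hodge class of positive degree in $H_2(Y,\mathbb Z)$ is the class of a genus 0 stable map.

Here is a standard consequence.

**Lemma 2.1.** *Let $\beta\in H_2(F,\mathbb Z)$ be a primitive Hodge class with $q(\beta)>0$ and $\beta\cdot g>0$. Then $\beta$ is the class of a genus 0 stable map to $F$.*

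*Proof.* In the Kuranishi space of $F$, the class $\beta$ remains of Hodge type along a smooth hypersurface. Choose very general points of this hypersurface tending to the origin. The corresponding manifolds $Y_k$ have Picard number one. They are projective by Huybrechts' criterion [Hu1], because $q(\beta)>0$.

Choose Kähler forms $\omega_k$ on $Y_k$ converging to a Kähler form of class $g$. Then $\beta\cdot\omega_k$ is positive and bounded for large $k$. By (RC), $\beta$ is represented on $Y_k$ by a genus 0 stable map. Gromov compactness gives a limit in $F$. ∎

## 3. The parity of a chord map

Let $S,T\subset X$ be integral surfaces, possibly equal and with arbitrary singularities. Among the ordered pairs $(y,z)\in S\times T$ with $y\ne z$, let

- $N(S,T)$ count those for which $\overline{yz}$ passes through a general point of $\mathbb P^5$;
- $M(S,T)$ count those for which $\overline{yz}$ lies in a general hyperplane $H$ and meets a general line of $H$.

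Both numbers are symmetric in $S$ and $T$, and both are even when $S=T$. The next identity replaces the double point formula used in [HT] and [L].

**Proposition 3.1.** *Put $\epsilon=1$ if $S=T$ and $\epsilon=0$ otherwise. Then*
$$N(S,T)=2M(S,T)-\deg S\,\deg T-S\cdot T+4\epsilon\deg S .$$

*Proof.* Let $\tau:\widetilde{X\times X}\to X\times X$ be the blow-up of the diagonal $\Delta$, with exceptional divisor $E$. Let $h_1,h_2$ be the pullbacks of $h$ from the two factors, so that $h_1E=h_2E$. Joining two points defines a morphism $\lambda:\widetilde{X\times X}\to G$. Let $W$ be the strict transform of $S\times T$. By Kleiman transversality,
$$N(S,T)=\int_W\lambda^*\sigma_4,\qquad M(S,T)=\int_W\lambda^*\sigma_{3,1},$$
where $\sigma_4$ and $\sigma_{3,1}$ are the usual Schubert classes.

The bundle $\lambda^*U$ contains $\mathcal O(-h_1)$ as a subbundle and has determinant $\mathcal O(-h_1-h_2+E)$. So its dual has Chern roots $a=h_1$ and $b=h_2-E$. We have
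$$\lambda^*\sigma_4=a^4+a^3b+a^2b^2+ab^3+b^4,\qquad \lambda^*\sigma_{3,1}=a^3b+a^2b^2+ab^3 .$$
Put $P(a,b)=a^4-a^3b-a^2b^2-ab^3+b^4$. Expanding $P(h_1,h_2-E)$ gives
$$\lambda^*(\sigma_4-2\sigma_{3,1})=P(h_1,h_2)+2h_1^3E+2h_1^2E^2-3h_1E^3+E^4 .$$
Since $c(T_X)=1+3h+6h^2+2h^3+\cdots$, the key formula for a blow-up [Fu, Proposition 6.7(a)] gives
$$\tau^*[\Delta]=2h_1^3E-6h_1^2E^2+3h_1E^3-E^4 .$$
Therefore
$$\lambda^*(\sigma_4-2\sigma_{3,1})=P(h_1,h_2)-\tau^*[\Delta]+4h_1^3E-4h_1^2E^2 .$$

Now integrate over $W$. The first two terms give $-\deg S\deg T$ and $-S\cdot T$. The third gives zero, since $\dim S=2$. The cycle $h_1^2\cdot W$ is a sum of $\deg S$ fibres of $W\to S$ over general points $y\in S$. Such a fibre is the strict transform of $T$ in $\operatorname{Bl}_yX$. On it, $E^2$ has degree $-\operatorname{mult}_yT=-\epsilon$. ∎

Put $\delta(S,T)=N(S,T)$ if $S\neq T$, and $\delta(S,S)=N(S,S)/2$. For an effective cycle $Z=\sum m_iS_i$ with distinct integral components, define
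$$\delta(Z)=\sum_{i\le j}m_im_j\,\delta(S_i,S_j)=\frac12\sum_{i,j}m_im_jN(S_i,S_j).$$
Write $D_i=\deg S_i$ and $D=\deg Z$. Proposition 3.1 gives
$$\delta(Z)=\sum_{i,j}m_im_jM(S_i,S_j)+2\sum_im_i^2D_i-\frac{D^2+Z^2}{2}.\tag{2}$$
The first two terms are even, and $-(D^2+Z^2)/2=\frac12\operatorname{disc}Z-2Z^2$. Hence
$$\delta(Z)\equiv\tfrac12\operatorname{disc}Z\pmod 2.\tag{3}$$

The number $\delta(S,T)$ counts chords through a general point of $\mathbb P^5$. When this point moves into $X$, some chords may become lines contained in $X$. We show that they do so in even number.

**Proposition 3.2.** *The integer $\delta(S,T)-\deg\rho_{S,T}$ is nonnegative and even.*

*Proof.* If the general chord lies in $X$, both numbers are zero. Assume that it does not.

Choose a smooth projective variety $W'$ with a birational morphism to $S*T$, such that the map to $G$ is a morphism. Let $\pi:\mathcal P\to W'$ be the pullback of the universal line, and let $\operatorname{ev}:\mathcal P\to\mathbb P^5$ be the natural map. Then $\operatorname{ev}_*[\mathcal P]=\delta(S,T)[\mathbb P^5]$. So the effective divisor $\operatorname{ev}^*X$ satisfies
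$$\operatorname{ev}_*\operatorname{ev}^*X=\delta(S,T)\,X .$$

On the generic fibre of $\pi$, this divisor is $y+z+\rho_{S,T}(y,z)$. The components coming from $y+z$ map into $S\cup T$ and contribute zero. The third point contributes $\deg\rho_{S,T}$.

Every other component has the form $\pi^{-1}(\Gamma)$, where $\Gamma\subset W'$ is a prime divisor whose image $\Theta\subset G$ lies in $F$. Its contribution is zero unless $\Theta$ is a divisor in $F$. In that case the contribution is a multiple of the number of lines of $\Theta$ through a general point $x\in X$. This number is $\Theta\cdot C_x$, where $C_x\subset F$ is the smooth curve of lines through $x$.

In affine coordinates centred at $x$, write the equation of $X$ as $f_1+f_2+f_3$, with $f_i$ homogeneous of degree $i$. The lines through $x$ sweep out the complete intersection $X\cap\{f_1=f_2=0\}$. Thus $\varphi[C_x]=2h^2$, and
$$\Theta\cdot C_x=\alpha^{-1}[\Theta]\cdot 2h^2$$
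is even. ∎

**Corollary 3.3.** *Suppose that $X$ contains an effective 2-cycle $Z$ with rational components and $\operatorname{disc}Z\equiv2\pmod4$. Then some chord map of components of $Z$ is a unirational parametrization of odd degree at most $\delta(Z)$.*

*Proof.* By (3), $\delta(Z)$ is odd. So some $\delta(S_i,S_j)$ is odd, and it is at most $\delta(Z)$. Apply Proposition 3.2. ∎

The following refinement is needed only for the exact degree in Theorem B.

**Proposition 3.4.** *If $X$ contains no plane, then $\deg\rho_{S,S}=\delta(S,S)$ for every integral surface $S\subset X$.*

*Proof.* Suppose not. By the proof of Proposition 3.2, there is a prime divisor $\Theta\subset F$ whose lines cover $X$ and are limits of chords of $S$. A general $l\in\Theta$ passes through a general point of $X$. It is therefore free, with normal bundle $\mathcal N\cong\mathcal O(1)\oplus\mathcal O^2$.

The map from the universal line to $X$ is smooth of relative dimension one along free lines. So the free lines meeting a fixed curve form a family of dimension at most two. In particular $l$ avoids $\operatorname{Sing}S$.

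The line $l$ is not tangent to $S$. Otherwise $\Theta$ would be the closure of the family of all tangent lines at smooth points, which is irreducible of dimension at most three. Then $X$ would contain the tangent planes of $S$.

Consequently $l$ meets $S$ at two distinct smooth points $y$ and $z$. Near $l$, these points define holomorphic maps $\Theta\to S$. By the dimension bound above, both are submersions.

Let $A_y\subset\mathcal N_y$ and $A_z\subset\mathcal N_z$ be the two-dimensional images of $T_yS$ and $T_zS$. Every $s\in T_l\Theta\subset H^0(\mathcal N)$ satisfies $s(y)\in A_y$ and $s(z)\in A_z$. Each of these conditions defines a hyperplane, because $\mathcal N$ is globally generated. Hence
$$T_l\Theta=\{s:s(y)\in A_y\}=\{s:s(z)\in A_z\}.$$
Taking a nonzero section of $\mathcal O(1)$ that vanishes at $z$, we get $\mathcal O(1)_y\subset A_y$.

The subbundle $\mathcal O(1)\subset\mathcal N\subset\mathcal N_{l/\mathbb P^5}$ determines a plane $\Pi\supset l$. We have shown that $\Pi$ lies in the 3-space $\Lambda_y$ spanned by $l$ and the embedded tangent plane $\mathbb T_yS$.

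Now move $l$ in $\Theta$ while keeping $y$ fixed. The velocity is a section of $\mathcal N$ vanishing at $y$, hence a section of $\mathcal O(1)$. So $\Pi$ is the tangent plane along $l$ to the cone swept out. Projection from $\mathbb T_yS$ sends $l$ to a point of $\mathbb P^2$, and this point has zero derivative because $\Pi\subset\Lambda_y$. This holds at every nearby line, so $\Lambda_y$ is constant during the motion.

The cubic surface $X\cap\Lambda_y$ is integral, since $X$ contains no plane. It contains infinitely many lines through $y$. So it is a cone with vertex $y$ over an integral plane cubic. That cubic has finitely many flexes and singular points. After moving $l$ slightly, we therefore have $X\cap\Pi=2l+l'$ with $l'\ne l$ and $y\in l'$.

The same argument shows that $\Pi\subset\Lambda_z$ and that $X\cap\Lambda_z$ is a cone with vertex $z$. Hence $z\in l'$. Thus $l'=l$, a contradiction. ∎

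## 4. Proofs of Theorems A and C

A *scroll cycle* on $X$ is the pushforward to $X$ of the fundamental cycle of $\mathbb P(r^*U)$, where $r:R\to F$ is a nonconstant genus 0 stable map. Its class is $\varphi(r_*[R])$. Its components are unirational surfaces, hence rational. Define
$$\varrho(D,d)=\frac{D(D-3)}3+2-\frac d6 .$$
If $Z$ has degree $D$ and discriminant $d$, then $\varrho(D,d)=\frac12(D^2-Z^2)-D+2$.

**Lemma 4.1.** *Suppose that $X$ contains no plane. Let $Z$ be a scroll cycle of degree $D$ and discriminant $d$. Then $\delta(Z)\le\varrho(D,d)$. Equality holds if $Z$ is an integral surface with finitely many singular points.*

*Proof.* Write $Z=\sum_{i=1}^km_iS_i$. Each $D_i$ is at least 3, because a quadric surface in $X$ is residual to a plane.

Let $H$ be a general hyperplane. Put $C_i=S_i\cap H$, and $\nu_{ij}=\#(C_i\cap C_j)$ for $i\ne j$. The hyperplane $H$ contains none of the lines parametrized by $R$. Intersecting these lines with $H$ therefore gives a surjective morphism $R\to\bigcup C_i$. So the $C_i$ are rational and their union is connected. In particular $\sum_{i<j}\nu_{ij}\ge k-1$.

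A general projection $H\dashrightarrow\mathbb P^2$ maps the $C_i$ birationally onto distinct plane curves. The number $M(S_i,S_j)$ counts the pairs of distinct points in $C_i\times C_j$ with the same image. The genus formula and Bézout's theorem give
$$M(S_i,S_i)\le(D_i-1)(D_i-2),\qquad M(S_i,S_j)\le D_iD_j-\nu_{ij}\quad(i\ne j).$$
Substituting in (2), we obtain
$$\delta(Z)\le\frac{D^2-Z^2}2-\sum_im_i^2(D_i-2)-2\sum_{i<j}m_im_j\nu_{ij}.$$
Since $D_i\ge3$,
$$m_i^2(D_i-2)-(m_iD_i-2)=(m_i-1)\bigl(m_i(D_i-2)-2\bigr)\ge0 .$$
Hence
$$\delta(Z)\le\frac{D^2-Z^2}2-(D-2k)-2(k-1)=\varrho(D,d).$$

If $Z$ is integral with finitely many singular points, then $C_1$ is a smooth rational curve. Its general plane projection has exactly $(D-1)(D-2)/2$ nodes, so all the inequalities are equalities. ∎

**Lemma 4.2.** *Let smooth cubics $X_k$ converge to a smooth cubic $X$. Suppose that each $X_k$ contains a scroll cycle $Z_k$ of degree $D$ and discriminant $d$ with $\delta(Z_k)\le\varrho(D,d)$. Then so does $X$.*

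*Proof.* The space of genus 0 stable maps to $G$ of degree $D$ is compact. After passing to a subsequence, the maps defining the $Z_k$ converge to a stable map to $F(X)$. The $Z_k$ then converge to its scroll cycle $Z$. The family of smooth cubics is locally topologically trivial, so $Z$ has degree $D$ and discriminant $d$.

Choose $p\in\mathbb P^5$ general for $Z$ and for all the $Z_k$. Let $\Gamma_p\subset\mathbb P^5\times\mathbb P^5$ be the smooth locally closed sixfold of pairs $(y,z)$ such that $y,z,p$ are distinct and collinear. It meets the 4-cycle $Z\times Z$ in finitely many points, of total multiplicity $2\delta(Z)$. The same holds for each $Z_k$. Isolated intersections of complementary dimension persist, with their multiplicities, under small deformations. Hence $\delta(Z)\le\delta(Z_k)$ for large $k$. ∎

**Proof of Theorem A.** Let $X\in\mathcal C_d$. Choose a Hodge class $\gamma$ of discriminant $d$ with $\langle h^2,\gamma\rangle$ saturated. Adding $h^2$ to $\gamma$ preserves the discriminant and raises the degree by 3. So we may assume that $D=\deg\gamma$ satisfies
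$$\sqrt{2d}<D\le\sqrt{2d}+3 .$$
The class $\beta=\varphi^{-1}(\gamma)$ is primitive. By (1), $\beta\cdot g=D>0$ and $q(\beta)=(D^2-2d)/6>0$. Lemma 2.1 gives a scroll cycle $Z$ of class $\gamma$. If $X$ contains no plane, Lemma 4.1 gives
$$\delta(Z)\le\varrho(D,d)\le\frac{(\sqrt{2d}+3)\sqrt{2d}}3+2-\frac d6=\frac d2+\sqrt{2d}+2 .$$

Cubics containing a plane lie in $\mathcal C_8$, which is different from $\mathcal C_d$. So every $X\in\mathcal C_d$ is a limit of members of $\mathcal C_d$ containing no plane. Passing to a subsequence on which $D$ is constant, Lemma 4.2 gives a scroll cycle on $X$ of discriminant $d$ satisfying the same bound.

Since $d$ is even and $4\nmid d$, Corollary 3.3 completes the proof. ∎

**Proof of Theorem C.** The preceding proof shows that the first condition implies the second. The second clearly implies the third.

Suppose that $\deg\rho_{S,T}$ is odd. By Proposition 3.2, $\delta(S,T)$ is odd. For $S\neq T$ we have $\delta(S+T)=\delta(S)+\delta(T)+\delta(S,T)$. So in all cases $\delta(Z)$ is odd for one of the cycles $Z=S,\ T,\ S+T$. By (3), $\operatorname{disc}Z\equiv2\pmod4$. The saturation of $\langle h^2,Z\rangle$ then has rank two, and its discriminant $d$ divides $\operatorname{disc}Z$. Thus $X\in\mathcal C_d$ and $4\nmid d$. ∎

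## 5. Proof of Theorem B

We construct a scroll on a nodal cubic and deform it. The degeneration of the variety of lines to the Hilbert square of a sextic K3 surface is due to Hassett [H00, §6.3].

For a morphism $r:\mathbb P^1\to G$, define
$$I(r)=\{\zeta\in\operatorname{Sym}^2\mathbb P^1:\ V^\vee\to H^0(\zeta,r^*U^\vee)\text{ is not surjective}\}.$$
For $s\neq t$, we have $s+t\in I(r)$ exactly when the lines $r(s)$ and $r(t)$ meet. We have $2s\in I(r)$ exactly when $\mathbb P(r^*U)\to\mathbb P^5$ ramifies at some point over $s$. These sets form a closed subset in any family of maps, so finiteness of $I(r)$ is an open condition.

Suppose that $r$ is an embedding and $I(r)$ is finite. Then two different rulings meet in at most one point, and each ruling carries at most one ramification point. So $\mathbb P(r^*U)\to\mathbb P^5$ is an embedding outside a finite set. The scroll cycle is then an integral surface with finitely many singular points. We construct such a map $r$.

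### Step 1. A sextic K3 surface

Put $e=n+2\ge5$. Let $\Sigma$ be a very general K3 surface with Picard lattice $\mathbb Zf\oplus\mathbb Zc$, where
$$f^2=6,\qquad f\cdot c=e,\qquad c^2=0,$$
and $f$ lies in the positive cone. We refer to [Hu2] for its existence and for the standard facts about K3 surfaces used below.

We have $(xf+yc)^2=2x(3x+ey)$. Since $e\nmid4$, there is no class of square $-2$. Every nonzero isotropic class has $f$-degree a nonzero multiple of $e$. By Saint-Donat's theorems [SD], $f$ embeds $\Sigma$ in $\mathbb P^4$ as the intersection $\{Q=K=0\}$ of a quadric and a cubic. The surface contains no line and no plane cubic. The quadric is smooth, since a plane in it would cut a plane cubic on $\Sigma$.

The system $|c|$ is an elliptic pencil with integral fibres. The class $f-c$ has negative square, so it is not effective. Hence every fibre spans $\mathbb P^4$.

Some fibre $C$ is nodal. Otherwise all singular fibres would be cuspidal, so the $j$-invariant would have no poles and would be identically zero. The Jacobian fibration would then have a nonsymplectic automorphism of order three. It has the same rational transcendental Hodge structure as $\Sigma$. But for very general $\Sigma$, this Hodge structure has only scalar endomorphisms.

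### Step 2. A rational curve in $\Sigma^{[2]}$

Let $\mathbb P^1\to C$ be the normalization. Let $P^\circ\subset\operatorname{Sym}^2\mathbb P^1=\mathbb P^2$ be the complement of the point given by the two preimages of the node. Since $\mathbb P^1\to\Sigma$ is an immersion, it induces an immersion $P^\circ\to Y_0:=\Sigma^{[2]}$. This immersion is Lagrangian, because $P^\circ$ carries no nonzero holomorphic 2-form.

Let $R\subset P^\circ$ be a general line, and let $r_0:R\to Y_0$ be the restricted map. Distinct divisors of the pencil $R$ are disjoint, so $r_0$ is an embedding. The Lagrangian property gives an exact sequence
$$0\to\mathcal O(2)\oplus\mathcal O(1)\to r_0^*T_{Y_0}\to\mathcal O(-1)\oplus\mathcal O(-2)\to0 .$$
Therefore
$$h^0(r_0^*T_{Y_0})=5.\tag{4}$$

Write $H^2(Y_0,\mathbb Z)=H^2(\Sigma,\mathbb Z)\oplus\mathbb Z\eta$, where $2\eta$ is the divisor of nonreduced subschemes and $q(\eta)=-2$. Then $H_2(Y_0,\mathbb Z)=H^2(\Sigma,\mathbb Z)\oplus\mathbb Z\frac\eta2$. The universal subscheme over $R$ is the double cover $\mathbb P^1\to R$. It has two branch points and maps birationally to $C$. So $r_0$ has class
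$$\beta=c-\eta/2,\qquad q(\beta)=-1/2 .$$

For $\xi\in Y_0$, let $\bar l_\xi\subset\mathbb P^4$ be the line spanned by $\xi$. We need three facts.

**(a)** *Only finitely many pairs $s\ne t$ in $R$ satisfy $\bar l_s\cap\bar l_t\neq\emptyset$.*

Let $J\subset P^\circ\times P^\circ$ be the set of pairs of disjoint divisors whose lines meet. Suppose that $J$ has a component of dimension at least three. On it, some three of the four points are general points of $C$. Their plane then contains a fourth point of $C$, or is tangent to $C$ at one of the three. This is impossible, because a general hyperplane section of $C$ is reduced and in linearly general position. So $\dim J\le2$. The map $J\to(\mathbb P^2)^\vee$ sending a pair to the pencil it spans therefore has finite or empty general fibre.

**(b)** *For general $s\in R$, the tangent lines to $C$ at the two points of $s$ are disjoint.* This holds because $C$ is not a plane curve.

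**(c)** *For general $s\in R$, the line $\bar l_s$ is not contained in $\{Q=0\}$.* Otherwise every secant of $C$ would lie in the quadric, and $Q$ would vanish on the span of $C$.

### Step 3. A simultaneous resolution

Let $B$ be a small ball centred at $(0,Q,K)$ in the space of triples $b=(u,Q',K')$. Here $u\in\mathbb C$, and $Q',K'$ are forms of degrees 2 and 3 in $x_1,\dots,x_5$. Put
$$X_b=\{x_0Q'+K'=u^2x_0^3\},\qquad\Sigma_b=\{Q'=K'=0\}\subset\mathbb P^4 .$$
For $u\ne0$ the cubic $X_b$ is smooth. For $u=0$ its only singularity is a node at $o=(1:0:\dots:0)$.

Suppose that $u=0$. Since $\Sigma_b$ contains no line, [H00, Lemma 6.3.1] applies. It says that $F(X_b)$ is singular exactly along the surface of lines through $o$, which is a copy of $\Sigma_b$, and that the blow-up of this surface is $\Sigma_b^{[2]}$. The blow-down sends $\xi$ to the line $l_\xi$ residual to the cone over $\xi$ in the plane section $X_b\cap\langle o,\bar l_\xi\rangle$.

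Let $\mathcal F\to B$ be the family of varieties of lines. It is smooth over $B$ outside
$$\mathcal S=\{(l,b):u=0,\ o\in l\}.$$
Near a point of $\mathcal S$, write lines in the chart $x_0=1$ as $t\mapsto a+tv$, with one coordinate of $v$ equal to 1 and the same coordinate of $a$ equal to 0. Three of the equations of $\mathcal F$ say that the coefficients of $t^3,t^2,t$ in $(Q'+K')(a+tv)$ vanish. The fourth is
$$Q'(a)+K'(a)=u^2 .$$

Since $\Sigma_b$ and the quadric are smooth, the first three equations cut out a manifold that is smooth of relative dimension five over $B$. It contains the submanifold $\{a=0,\ v\in\Sigma_b\}$, with normal space $v^\perp/v$, where orthogonality is taken with respect to $Q'$. The function $Q'(a)+K'(a)$ vanishes to order two along this submanifold, and its Hessian on $v^\perp/v$ is nondegenerate. By the Morse lemma with parameters, $\mathcal F$ is locally the product of an open subset of $\mathcal S$ with
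$$\{z_1^2+z_2^2+z_3^2=u^2\},$$
compatibly with the map to $B$.

This threefold node has two small resolutions. Each is smooth over the $u$-line and restricts over $u=0$ to the blow-up of the surface node. The two local choices form an étale double cover of $\mathcal S$. The cover is trivial, because $\mathcal S$ is a family of K3 surfaces over a ball.

The local resolutions therefore glue to a smooth proper family $\mathcal Y\to B$ with a holomorphic map $\psi:\mathcal Y\to G$. Its fibres are $F(X_b)$ for $u\ne0$ and $\Sigma_b^{[2]}$ for $u=0$.

We next compute the Plücker class on $Y_0$. Let $\bar U$ be the rank two bundle of the lines $\bar l_\xi$, so that $c_1(\bar U^\vee)=f-\eta$. The quadratic forms on $\bar l_\xi$ vanishing on $\xi$ form a line bundle of class $3(f-\eta)-(2f-\eta)=f-2\eta$. Dividing the equation of the cubic by such a form gives a surjection $\mathcal O\oplus\bar U\to\mathcal O(f-2\eta)$ with kernel $\psi^*U$. Hence
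$$g=2f-3\eta.\tag{5}$$

Finally, $I(\psi\circ r_0)$ is finite. By (c), for all but finitely many $s\in R$ the line $l_s$ misses $o$ and projects isomorphically from $o$ onto $\bar l_s$. If $l_s$ and $l_t$ meet at a point other than $o$, then $\bar l_s$ and $\bar l_t$ meet. So by (a), $I(\psi\circ r_0)$ has finitely many points off the diagonal conic. By (b), it does not contain that conic.

### Step 4. Deforming the curve

The bundle $r_0^*T_{\mathcal Y}$ has degree zero and rank $\dim B+4$. So the space of holomorphic maps $\mathbb P^1\to\mathcal Y$ has dimension at least $\dim B+4$ at $r_0$. Each such map lands in a fibre of $\mathcal Y\to B$. By (4), the maps landing in $Y_0$ form a germ of dimension at most five.

Cutting by general local equations, we obtain an irreducible germ of maps through $r_0$ that has dimension $\dim B-1$ and is finite over $B$. Its image is a hypersurface germ $B'\subset B$. The class $\beta$ is of Hodge type along $B'$. By the Noether–Lefschetz theorem, $c$ is not of Hodge type on the very general $\Sigma_b$. Hence $B'\ne\{u=0\}$.

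For every $b\in B'$ near the centre with $u\ne0$, we thus obtain an embedding $r:\mathbb P^1\to F(X_b)$ of class $\beta$ with $I(r)$ finite. By (1) and (5), its scroll $S$ satisfies
$$\deg S=2e-3=2n+1,\qquad\operatorname{disc}S=\frac{(2n+1)^2+3}2=d .$$
The classes $\beta=c-\eta/2$ and $g/2=f-3\eta/2$ span a saturated sublattice of $H_2(Y_0,\mathbb Z)$, because $c$ and $f$ span one in $H^2(\Sigma,\mathbb Z)$. So $\langle h^2,S\rangle$ is saturated, and $X_b\in\mathcal C_d$.

For $u\ne0$, the family of equations parametrized by $B$ is transverse to the $\mathrm{GL}_6$-orbits. Indeed, its tangent space contains all cubic monomials except the $x_0^2x_i$ with $i\ge1$. Since $Q'$ is nondegenerate, the substitutions $x_i\mapsto x_i+a_ix_0$ supply the missing directions. Hence the cubics parametrized by $B'\setminus\{u=0\}$ depend on 19 moduli, and they are Zariski dense in $\mathcal C_d$.

### Step 5. Conclusion

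The existence of an embedding $r:\mathbb P^1\to F(X)$ with $I(r)$ finite, whose scroll has degree $2n+1$ and discriminant $d$, is a constructible condition on $X$. By Step 4, it holds for general $X\in\mathcal C_d$. The scroll $S$ is then rational and has finitely many singular points.

A general $X\in\mathcal C_d$ contains no plane. Proposition 3.4 and Lemma 4.1 therefore give
$$\deg\rho_{S,S}=\delta(S)=\varrho(2n+1,d)=n^2-n+1 .$$

By Lemma 4.2, every $X\in\mathcal C_d$ contains a scroll cycle $Z$ of discriminant $d$ with $\delta(Z)\le n^2-n+1$. Since $n^2+n+1$ is odd, $d\equiv2\pmod 4$. Corollary 3.3 gives the last assertion of Theorem B. ∎
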